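# Lattices that are optimal for source and channel coding in every norm, with polynomial-time algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every log-concave distribution $\mu$ on $\mathbb R^n$, we construct in randomized polynomial time a single lattice that is asymptotically optimal both as a source code and as a channel code, and whose encoder and decoder run in polynomial time. The encoder rounds *every* point of $\mathbb R^n$ to the lattice with error in $(1+n^{-c})K$, where $K$ is any given convex body carrying most of the mass of $\mu$. The decoder corrects noise drawn from $\mu$, while the log-determinant of the lattice is within $n^{1-c}$ of the entropy of $\mu$. Here $c>0$ is an absolute constant, and no independence, stationarity or symmetry is assumed. In particular, every norm has a lattice covering of density $\exp(O(n^{1-c}))$ with a polynomial-time covering algorithm. The lattices can be nested, which gives efficient Wyner–Ziv and Gelfand–Pinsker schemes under convex constraints.

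**Keywords:** lattice codes; source coding; channel coding; binning; lattice coverings; log-concave measures; polar lattices.

## 1 Introduction

Coding with side information calls for structured codes that are good for quantization and for error correction at once [ZSE]. Wainwright and Martinian [WM] showed that a compound of two sparse graphical codes has this property for the binary symmetric source and channel, under exhaustive encoding and decoding. They named efficient algorithms as the next step, and pointed toward more general sources and channels.

These two goals pull against each other. Random coding arguments see only the volume of a distortion ball or the entropy of a noise distribution, and so apply in great generality. Efficient algorithms usually need the distortion or log-likelihood to be a sum of local terms. This excludes examples as basic as quantizing a matrix in the operator norm. We show that on $\mathbb R^n$, convexity is enough for polynomial-time algorithms to reach the volume bounds.

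### 1.1 Previous work

For memoryless problems, polar codes are efficient and optimal for channel coding [Ari], lossy compression and binning [KU], and they approach capacity polynomially fast [GX]. Spatial coupling yields capacity under message passing [KRU], even at fixed degrees [Kas], and has been studied for compression [AMV].

Over $\mathbb R^n$, good lattices exist for channel coding [Pol, Loe], for covering by any convex body [Rog, ORW, OAI], and for several Euclidean criteria at once [ELZ]. These existence proofs provide no efficient algorithms. Polar lattices are efficient and optimal for white Gaussian noise [LYLW], for squared error [LLLB], and for both simultaneously [LYLLB].

For general convex bodies, the closest algorithmic result we know is due to Dadush [Dad]. His deterministic construction has covering density $3^n$ for symmetric bodies and $7^n$ in general, and both construction and rounding take time $2^{O(n)}$. To our knowledge, no polynomial-time covering algorithm for general norms was known even at density $2^{O(n)}$.

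### 1.2 Contributions

We obtain covering density $\exp(O(n^{1-c}))$ for every convex body, with randomized polynomial-time construction and rounding. The same lattice is an efficiently decodable channel code at the entropy limit. It compounds three ingredients.

1. **A random rotation.** When the rotated coordinates are revealed in short batches, most batches are conditionally close to Gaussian, with a variance that is known in advance. This builds on central limit theorems for random projections [EK, RP] and on stochastic localization [Eld, EM].
2. **Polar lattices** on these batches, tuned to their variances.
3. **A few uncoded coordinates** that record the extra choices a quantizer needs. The decoder reads these choices directly, so one lattice serves both purposes. This device, and the passage from most targets to all targets, adapt ideas of Rogers [Rog].

Section 2 gives background. Section 3 describes the construction and states the main results, and Section 4 applies them to coding with side information. Sections 5 and 6 prove source and channel coding optimality, with technical lemmas deferred to the appendices. Section 7 concludes.

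## 2 Background

Throughout, $n$ is large, logarithms are natural, and $c,C$ are positive absolute constants whose values may change. The notation $\tilde O$ hides powers of $\log n$, and *negligible* means $n^{-\omega(1)}$. Algorithms work in the real-number model, with elementary functions and uniform and Gaussian variates. We write $\varphi_s$ for the density of $N(0,s^2I)$, and $\|x\|_K=\inf\{a>0:x\in aK\}$.

### 2.1 Log-concave measures

Let $X$ have law $\mu$, log-concave density $f$ and differential entropy $h(\mu)$. Algorithms access $f$, up to a constant factor, through an evaluation oracle. We call $\mu$ *normalized* if
$$|\mathbb EX|\le 0.01,\qquad I\preceq \operatorname{Cov}X\preceq(\log n)I .$$
Under the usual oracle guarantees, an affine map that normalizes $\mu$ can be found in randomized polynomial time [LV]. For a convex body, these guarantees are an inscribed and a circumscribed ball.

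We use the following known facts, where $\mu$ is normalized and $G\sim N(0,I_n)$.

- **(F1)** The Poincaré constant is $\tilde O(1)$ for $\mu$ [Kla], $1$ for $G$, and $O(1/n)$ for Haar measure on $SO(n)$ with the Hilbert–Schmidt metric. Poincaré inequalities tensorize, and a constant $P$ implies $\|F-\mathbb EF\|_p\le C_p\sqrt P\,\|\nabla F\|_p$ for $p\ge2$ [Led, Mec]. By Borell's lemma, $\|\langle u,X\rangle\|_p\le Cp\sqrt{\log n}$ for unit $u$, and $\||X|\|_p\le Cp\sqrt{n\log n}$.
- **(F2)** If $\pi$ is $\tau$-strongly log-concave, then $\operatorname{Var}_\pi F\le\tau^{-1}\mathbb E_\pi|\nabla F|^2$. The squared distance between the means of $\pi$ and any $\pi'$ is at most $2D(\pi'\|\pi)/\tau$ [Led].
- **(F3)** If $F$ is $\lambda$-Lipschitz on $SO(m)$, then $\mathbb P(F>\mathbb EF+u)\le e^{-cmu^2/\lambda^2}$ [Mec].
- **(F4)** If $K$ is convex with $0$ in its interior and $\Sigma=\operatorname{Cov}X$, then $\mathbb E\|\Sigma^{1/2}G\|_K\le C\log n\cdot\mathbb E\|X-\mathbb EX\|_K$. This is the comparison theorem of Bizeul and Klartag [BK].
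- **(F5)** Let $H$ be a convex quadratic with polynomially bounded coefficients. In polynomial time and to any inverse polynomial accuracy, one can sample from the density proportional to $fe^{-H}$ (in total variation), estimate its mean, and estimate $\int fe^{-H}$ (in relative error). The estimates fail with negligible probability [LV].
- **(F6)** $\operatorname{Var}(\log f(X))\le n$ [FMW].

### 2.2 Source and channel coding with lattices

A lattice $\Lambda$ is a source code for a body $K$ if $\Lambda+K=\mathbb R^n$. This forces
$$\det\Lambda\le\operatorname{vol}K,\tag{1}$$
and the ratio $\operatorname{vol}K/\det\Lambda$ is the *covering density*.

The lattice is a channel code for $\mu$ if $X$ can be recovered from the coset $X+\Lambda$, which is the same as recovering any $v\in\Lambda$ from $v+X$. Once the decoder's randomness is fixed, the correctly recovered points form a set of volume at most $\det\Lambda$. By (F6), $f(X)\le e^{-h(\mu)+n^{2/3}}$ with probability at least $1-n^{-1/3}$. Success probability $1/2$ therefore forces
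$$\log\det\Lambda\ge h(\mu)-n^{2/3}-1.\tag{2}$$

### 2.3 Polar lattices

Let $1/\sigma$ be the largest power of two not exceeding $n^\alpha$, and put
$$\gamma=\sigma^2,\qquad q=\sigma^{-3},\qquad L=q\gamma=1/\sigma,\qquad b=\sigma^{-D}.$$
The integer $D$ and the number $\alpha>0$ are absolute constants fixed in Section 3.1. The next lemma collects known properties of polar lattices in the form we need. Appendix A gives a proof.

**Lemma 1.** *For $s\in[\sigma/2,\log n]$ one can compute, with negligible failure probability, lattices $L\mathbb Z^b\subseteq\Lambda^-(s)\subseteq\Lambda^+(s)\subseteq\gamma\mathbb Z^b$ with the following properties. All computations take polynomial time.*

*(a) $\Lambda^+(s)$ is generated by $\Lambda^-(s)$ and at most $Cb^{1-c}\log q$ extra vectors, where $c,C$ do not depend on $D$ or $\alpha$.*

*(b) A vector $e\sim\varphi_s$ can be recovered from $e+\Lambda^-(s)$ with error probability at most $n^{-4}$.*

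*(c) Given $t$, one can produce $e\in t+\Lambda^+(s)$ such that, if $t$ is uniform modulo $L\mathbb Z^b$, the law of $e$ is within $n^{-4}$ of $\varphi_s$ in total variation.*

*(d) For two given values $s'\ge s$, one can arrange that $\Lambda^-(s')\subseteq\Lambda^-(s)$.*

## 3 Optimality of compound lattices

### 3.1 The construction

**Parameters.** Set
$$\varepsilon=\sigma^{1/2},\quad\delta=\sigma^{10},\quad\theta=b^{-10},\quad\tau=\theta^4,\quad J=\lceil\log^2n\rceil,\quad\kappa=\lceil5\log n\rceil .$$
First choose $D\ge11$ so that the bound in Lemma 1(a) is at most $\delta b/8$. Then choose $\alpha$ so small that each of the finitely many fixed powers of $1/\sigma$ arising below is at most $n^{1/20}$.

**The variance profile.** Let $X\sim\mu$, let $G,G'$ be standard Gaussian, and let $O\in SO(n)$ be Haar distributed, all independent. Coordinates always refer to the columns $o_1,\dots,o_n$ of $O$, so that $x_i=\langle o_i,x\rangle$. Let $P_k$ project onto the first $k$ columns, and let $Q_k=I-P_k$. Define
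$$Z=X+\sigma G,\qquad Y=X+\tau^{-1/2}G',$$
$$m_k=\mathbb E[X\mid O,Y,P_kZ],\qquad \rho_k=|Q_k(Z-m_k)|,\qquad a_k=\mathbb E\rho_k^2 .$$
The role of $Y$ is to make the conditional law of $X$, namely
$$\pi_k(x)\propto f(x)\exp\Big(-\frac\tau2|x-Y|^2-\frac1{2\sigma^2}|P_k(x-Z)|^2\Big),\tag{3}$$
$\tau$-strongly log-concave. Since $a_k$ is the minimum mean squared error in estimating $Q_kZ$, it is nonincreasing in $k$ and satisfies
$$\sigma^2(n-k)\le a_k\le2(n-k)\log n .$$
By simulation and (F5), compute estimates $\tilde a_k$ with $|\tilde a_k-a_k|\le\theta n$. We condition on the success of this step and of the computations in Lemma 1. Both take place before the rotation used in the lattice is drawn.

**Coded and plain coordinates.** Let $N=b\lceil\theta^2n/b\rceil$, and call $\{rN+1,\dots,(r+1)N\}$ *segment $r$*. This segment is *coded* if
$$r\ge1,\qquad(r+1)N\le(1-\delta)n,\qquad\tilde a_{(r-1)N}-\tilde a_{(r+1)N}\le4\theta n .$$
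All other coordinates are *plain*. By monotonicity, only $\tilde O(1/\theta)$ segments violate the last condition. Hence the number of plain coordinates lies between $\delta n$ and $3\delta n$.

For a coded segment, put $s_r^2=\tilde a_{rN}/(n-rN)$. Then $s_r\in[\sigma/2,\log n]$, and
$$\Big|\frac{a_k}{n-k}-s_r^2\Big|=\tilde O(\theta/\delta)\qquad\text{for }(r-1)N\le k\le(r+1)N.\tag{4}$$
Split each coded segment $r$ into *batches* of $b$ consecutive coordinates, and place a copy of $\Lambda^-(s_r)$ on each. Let $\Lambda_0$ be the direct sum of all these copies.

**The lattice.** Let $\mathcal D=(\gamma\mathbb Z/L\mathbb Z)^{\rm coded}$. Form a list of vectors in $(\gamma\mathbb Z)^{\rm coded}$ consisting of:

- for each batch, the extra vectors of Lemma 1(a);
- for each batch, $J$ independent uniform *dithers* $d_1,\dots,d_J$ from $\gamma\mathbb Z^b/L\mathbb Z^b$, supported on that batch;
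- $\kappa$ independent uniform *shifts* $\omega_1,\dots,\omega_\kappa$ from $\mathcal D$.

The list has at most $\delta n$ entries. Assign them to distinct plain coordinates. Let $w_i$ be the vector assigned to coordinate $i$, or $0$ if there is none. Writing coded coordinates first, define
$$\Lambda=\Big\{\Big(\lambda+\sum_{i\ \rm plain}c_iw_i,\ (Lc_i)_{i\ \rm plain}\Big):\ \lambda\in\Lambda_0,\ c_i\in\mathbb Z\Big\}.\tag{5}$$
Note that $qw_i\in(L\mathbb Z)^{\rm coded}\subseteq\Lambda_0$ for every $i$.

### 3.2 Main results

In both theorems, $\mu$ is any normalized log-concave measure, $\Lambda$ is the lattice (5), and $\varepsilon\le n^{-c}$.

**Theorem 1 (source coding).** *Let $K$ be a convex body with $\mu(K)\ge1-n^{-1/3}$. With probability at least $1-n^{-c}$ over the construction, $\Lambda+(1+\varepsilon)K=\mathbb R^n$, and the following holds. Given any $t\in\mathbb R^n$ and a membership oracle for $K$, one can find $v\in\Lambda$ with $t-v\in(1+\varepsilon)K$ in expected polynomial time.*

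**Theorem 2 (channel coding).** *With probability at least $1-n^{-c}$ over the construction,*
$$|\log\det\Lambda-h(\mu)|\le2\varepsilon n,$$
*and a polynomial-time decoder recovers $X\sim\mu$ from $X+\Lambda$ with probability at least $1-n^{-c}$.*

Taking $\mu$ uniform on a convex body, we meet the bounds (1) and (2) simultaneously.

**Corollary 1.** *Let $K$ be a convex body given by a membership oracle. In randomized polynomial time one can compute a translate $K_0$ of $K$ and a lattice $\Lambda$ such that, with probability at least $1-n^{-c}$:*

*(a) $(1-n^{-c})\operatorname{vol}K\le\det\Lambda\le(1+\varepsilon)^n\operatorname{vol}K$;*

*(b) every point of $\mathbb R^n$ can be rounded to $\Lambda$ in expected polynomial time, with error in $(1+\varepsilon)K_0$;*

*(c) noise uniform on $K_0$ can be corrected in polynomial time with probability at least $1-n^{-c}$.*

*If $K$ is the unit ball of a norm, one can take $K_0=K$. The covering in (b) has density at most $2e^{\varepsilon n}$.*

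*Proof.* Normalize the uniform measure on $K$, using a linear map if $K=-K$. Apply both theorems and map the lattice back. The bounds in (a) follow from (b), (c) and the volume arguments of Section 2.2. ∎

## 4 Consequences for coding with side information

### 4.1 Nested lattices

**Proposition 1.** *Let $X_1=X_2+X'$ with $X'$ independent of $X_2$, and suppose that the laws $\mu_1,\mu_2$ of $X_1,X_2$ are normalized and log-concave. One can construct lattices $\Lambda_1\subseteq\Lambda_2$ that satisfy Theorems 1 and 2 for $\mu_1$ and $\mu_2$ respectively. In particular, $\log[\Lambda_2:\Lambda_1]$ is then within $4\varepsilon n$ of $h(\mu_1)-h(\mu_2)$.*

*Proof.* Revealing $X'$ turns the estimation problem for $X_1$ into that for $X_2$, so the profiles satisfy $a_k^{(1)}\ge a_k^{(2)}$. Declare a segment coded if it qualifies for both measures. Replace $s_r^{(1)}$ by $\max(s_r^{(1)},s_r^{(2)})$, which preserves (4). Use one rotation, and one list containing the extra vectors for both measures. The bounds on the number of plain coordinates and on the length of the list still hold, and the proofs below are unaffected by additional list entries. Lemma 1(d) and (5) give the inclusion. ∎

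The cosets of $\Lambda_1$ in $\Lambda_2$ can be indexed in polynomial time by integer linear algebra.

### 4.2 Source coding with side information

A source $S=T+V$ is to be reproduced by a decoder that alone knows $T$. Let $U\sim\mu_2$ be independent of $V$, let $\mu_1$ be the law of $U-V$, and assume the hypotheses of Proposition 1.

**Corollary 2.** *Let $K$ be a convex body with $\mu_2(K)\ge1-n^{-1/3}$. There is a polynomial-time scheme with shared randomness that sends at most*
$$h(U-V)-h(U)+5\varepsilon n$$
*nats and achieves $S-\hat S\in(1+\varepsilon)K$ with probability at least $1-n^{-c}$.*

The proof uses the details of both algorithms and appears in Section 6.4.

### 4.3 Channel coding with side information

Consider the channel with output $x+S+X_2$. Here $x$ is the input, $S$ is a host signal known only to the encoder, and $X_2\sim\mu_2$ is independent noise. Assume the hypotheses of Proposition 1.

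**Corollary 3.** *Let $K$ be a convex body, given by a membership oracle, with $\mu_1(K)\ge1-n^{-1/3}$. For every host signal one can send*
$$h(\mu_1)-h(\mu_2)-4\varepsilon n$$
*nats in expected polynomial time, with input always in $(1+\varepsilon)K$ and error probability at most $n^{-c}$.*

*Proof.* Represent the message by a coset $v_0+\Lambda_1$ with $v_0\in\Lambda_2$. By Theorem 1, find $v\in\Lambda_1$ with $x=v_0-S-v\in(1+\varepsilon)K$. The channel output is $v_0-v+X_2$. By Theorem 2 the receiver recovers $v_0-v$, and hence its coset. ∎

These rates are the counterparts of the binary rates $h(D*p)-h(D)$ and $h(w)-h(p)$ in [WM]. We do not claim that they are optimal at every distortion or signal-to-noise ratio.

## 5 Proof of source coding optimality

### 5.1 Set-up

The following three lemmas are proved in Appendices B–D. The first says that the estimation error has an almost deterministic length.

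**Lemma 2.** *For every $k$, $\ \mathbb P\big(|\rho_k-\sqrt{a_k}|>n^{1/4}\big)\le n^{-3}$.*

Call a number $\rho$ *$k$-admissible* if $|\rho-\sqrt{a_k}|\le3\sqrt{\theta n}$. Note that $n^{1/4}\le\sqrt{\theta n}$.

**Lemma 3.** *Let segment $r$ be coded, let $(r-1)N\le k\le(r+1)N$, and let $w\in\mathbb R^{n-k}$ have $k$-admissible length. Let $A$ be a uniformly random $b\times(n-k)$ matrix with orthonormal rows. Then the density of $Aw$ is at most $1.1\varphi_{s_r}$ on the ball $\{|y|\le b\}$, and it has mass at most $e^{-b}$ outside this ball.*

The third lemma gives a similar bound with the rotation held fixed.

**Lemma 4.** *Consider a batch $k+1,\dots,k+b$ in segment $r$. Let $A$ have rows $o_{k+1},\dots,o_{k+b}$, and let $p$ be the conditional density of $AZ$ given $(O,Y,P_kZ)$. Then*
$$\xi:=\int\big(p(Am_k+y)-2.2\,\varphi_{s_r}(y)\mathbf 1\{|y|\le b\}\big)_+\,dy$$
*satisfies $\mathbb E\xi=O(n^{-3})$.*

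### 5.2 Quantizing a uniform target

The basic procedure, called a *sweep*, takes a target $t$ on the coded coordinates. It draws $Y$ from its marginal law and then generates a vector $\hat Z$ in coordinate order. All conditional laws are evaluated at the coordinates generated so far, using (F5). A plain coordinate is drawn from its conditional law. A batch with target $t'$ is generated as follows.

1. Compute $\hat m$ within $1/n$ of $m_k$, and put $g(y)=\varphi_{s_r}(y-A\hat m)$.
2. For $j=1,\dots,J$, apply Lemma 1(c) to $t'-d_j-A\hat m$ to obtain $e_j$. Put $y_j=A\hat m+e_j$.
3. Accept each $y_j$ independently with probability $\min\{1,\,p(y_j)/(3g(y_j))\}$. Output the first accepted value, or $y_1$ if none is accepted.

On every batch, $t'$ minus the output lies in $\Lambda^+(s_r)+d_j$ for some $j$. The sweep therefore provides integers $\bar c_i$ such that
$$t-\hat Z_{\rm coded}\in\Lambda_0+\sum_i\bar c_iw_i.\tag{6}$$
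We run (F5) with accuracy $n^{-5}$, and abort a sweep that exceeds a fixed polynomial time bound.

**Lemma 5.** *Suppose that $t$ is uniform modulo $L$ and independent of $O$ and the dithers. Then $(O,\hat Z)$ is within $O(n^{-2})$ of $(O,Z)$ in total variation.*

*Proof.* Fix a batch and condition on $O$, $Y$ and the earlier coordinates. The target $t'$ and the dithers of this batch remain independent and uniform. Let $u=t'\bmod\gamma\mathbb Z^b$. Given $u$, the points $t'-d_j$ are i.i.d. modulo $L$, so the $y_j$ are i.i.d. as well. Each $y_j$ is congruent to $u$, and its unconditional law is within $n^{-4}$ of $g$. At a cost of $O(Jn^{-4})$ in total variation, we may thus assume that the $y_j$ are drawn from the conditional law $g(\cdot\mid u)$.

Put $\tilde p=\min(p,3g)$. For $|y|\le b$ we have $2.2\varphi_{s_r}(y)\le3g(Am_k+y)$, so $\int(p-\tilde p)\le\xi$. Let $g^\circ,p^\circ,\tilde p^\circ$ be the densities of the reductions modulo $\gamma\mathbb Z^b$, relative to the uniform distribution. Both $g$ and $p$ are mixtures of Gaussians of standard deviation at least $\sigma/2$, whereas $\gamma=\sigma^2$. By Poisson summation, $g^\circ$ and $p^\circ$ are uniformly within a negligible amount of $1$. Up to negligible terms, it follows that $\mathbb E_u|\tilde p^\circ(u)-1|\le\xi$.

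Given $u$, each proposal is accepted with probability $\tilde p^\circ(u)/(3g^\circ(u))$. This exceeds $1/7$ outside a set of values $u$ of measure $O(\xi+n^{-3})$, and $(6/7)^J$ is negligible. An accepted proposal has law $\tilde p(\cdot\mid u)$. Since $u$ is uniform, the output is within $O(\xi+n^{-3})$ of $\tilde p$, and hence of $p$.

Finally, couple the sweep with the exact generation of $Z$ until they first disagree. The probability of a disagreement is at most the sum of the expected one-step errors under the exact process. There are at most $n$ steps, and by Lemma 4 each contributes $O(n^{-3})$. ∎

### 5.3 Small random errors have small norm

**Lemma 6.** *If $\mu(K)\ge1-n^{-1/3}$, then $\mathbb E\|G\|_K=\tilde O(1)$. Moreover, there is a function $M(O)$ with $\mathbb EM(O)=\tilde O(\sigma)$ and the following property. For fixed $O$, let $R$ have independent mean-zero coordinates, bounded by $\gamma$ on coded coordinates and by $qL$ on plain ones. Then $\mathbb E\|R\|_K\le M(O)$.*

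*Proof.* A one-dimensional marginal of $\mu$ has density at most $1$, and by Grünbaum's inequality it has mass at most $1-1/e$ below its mean. A half-space $\{\langle u,x\rangle\le0.1\}$ with $|u|=1$ therefore has measure below $3/4$. By separation, $K$ contains the ball of radius $0.1$ about the origin.

Thus $\|\cdot\|_K$ is $10$-Lipschitz, and its median under $\mu$ is at most $1$. By (F1), $\mathbb E\|X-\mathbb EX\|_K=\tilde O(1)$. Since $\Sigma\succeq I$, Jensen's inequality and (F4) give
$$\mathbb E\|G\|_K\le\mathbb E\|\Sigma^{1/2}G\|_K=\tilde O(1).$$

Let $\lambda_i$ be the stated bound on $|R_i|$, and let $g_i$ be independent standard Gaussians. A mean-zero variable bounded by $\lambda_i$ is dominated in the convex order by $\sqrt{\pi/2}\,\lambda_ig_i$. So we may take
$$M(O)=\sqrt{\pi/2}\ \mathbb E_g\Big\|\sum_i\lambda_ig_io_i\Big\|_K .$$
For Haar $O$ this sum is rotation invariant, which gives $\mathbb EM(O)\le C|\lambda|n^{-1/2}\,\mathbb E\|G\|_K$. Finally, $|\lambda|^2\le n\sigma^4+3\delta n\sigma^{-8}\le4\sigma^2n$. ∎

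### 5.4 From most targets to all targets

For $x\in\mathcal D$, run a sweep on $x+\zeta$, where $\zeta$ is uniform on $[-\gamma/2,\gamma/2)^{\rm coded}$. Given $O$ and the dithers, call $x$ *good* if
$$\mathbb P\big(\hat Z-\zeta\in(1+\varepsilon/2)K\big)\ge1/2 .$$
If $x$ is uniform, then $x+\zeta$ is uniform modulo $L$. By Lemmas 5 and 6, the displayed event then fails with overall probability at most
$$O(n^{-2})+n^{-1/3}+\mathbb P(\sigma\|G\|_K>\varepsilon/4)+\mathbb P(\|-\zeta\|_K>\varepsilon/4)=\tilde O(\sigma^{1/2}).$$
So, except with probability $\tilde O(\sigma^{1/4})$, the set $\mathcal B_0$ of points that are not good has density $\beta_0\le\sigma^{1/4}$.

The shifts are independent of $\mathcal B_0$. Let $\mathcal B_i=\mathcal B_{i-1}\cap(\mathcal B_{i-1}+\omega_i)$, and let $\beta_i$ be its density. Then $\mathbb E[\beta_i\mid\mathcal B_{i-1}]=\beta_{i-1}^2$, so $\beta_i\le\beta_{i-1}^{3/2}$ except with conditional probability $\beta_{i-1}^{1/2}$. All these inequalities hold except with probability $O(\sigma^{1/8})$. In that case $(3/2)^\kappa\ge n^2$ gives
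$$\beta_\kappa\le\sigma^{n^2/4}<q^{-n}\le1/|\mathcal D| ,$$
so $\mathcal B_\kappa$ is empty. Hence for **every** $x\in\mathcal D$ there is a set $I\subseteq\{1,\dots,\kappa\}$ such that $x-\sum_{i\in I}\omega_i$ is good. We may also assume $M(O)\le\sigma^{2/3}$, which fails with probability $\tilde O(\sigma^{1/3})$.

*Proof of Theorem 1.* Fix a construction with these two properties, and any $t\in\mathbb R^n$. By *unbiased rounding* to an arithmetic progression we mean choosing one of the two neighboring points at random so that the error has mean zero.

Round the coded coordinates of $t$ to $\gamma\mathbb Z$, independently and without bias, to obtain $x$. For each of the polynomially many sets $I$, run a sweep on $x-\sum_{i\in I}\omega_i+\zeta$ with fresh randomness. The shifts belong to the list, so (6) gives integers $\bar c_i$ with
$$x+\zeta-\hat Z_{\rm coded}\in\Lambda_0+\sum_i\bar c_iw_i .$$
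For each plain $i$, round $t_i-\hat Z_i$ independently and without bias to a point $Lc_i$ of $L(\bar c_i+q\mathbb Z)$. Since $qw_i\in\Lambda_0$, the vector
$$v=\big(x+\zeta-\hat Z_{\rm coded},\ (Lc_i)_i\big)$$
lies in $\Lambda$. It satisfies $t-v=(\hat Z-\zeta)+R'+R$, where $R'$ and $R$ are the coded and plain rounding errors.

Consider the first set $I$ for which $x-\sum_{i\in I}\omega_i$ is good. Lemma 6 applies to $R'$, and also to $R$ conditionally on all earlier choices. Hence $\|R'\|_K+\|R\|_K>\varepsilon/2$ has probability $O(\sigma^{1/6})$. It follows that $t-v\in(1+\varepsilon)K$ with probability at least $1/3$. Test all candidates with the oracle, and repeat until one succeeds. ∎

## 6 Proof of channel coding optimality

### 6.1 The auxiliary observation is dispensable

The decoder does not know $Y$, so it must use $m_k^0=\mathbb E[X\mid O,P_kZ]$ in place of $m_k$. The next lemma, proved in Appendix E, shows that this matters little for most $k$.

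**Lemma 7.** $\displaystyle\sum_{k<n}\mathbb E|Q_k(m_k-m_k^0)|^2=\tilde O(\tau n^2)$.

### 6.2 The decoder

Given $v+X$ with $v\in\Lambda$, the decoder proceeds as follows.

1. Add $\sigma G$, obtaining $v+Z$.
2. Round each plain coordinate to the nearest multiple $Lc_i$ of $L$, and subtract the lattice vector $(\sum_ic_iw_i,(Lc_i)_i)$. If $|Z_i|<L/2$ for all plain $i$, what remains is $Z$ plus a vector of $\Lambda_0$.
3. Process the coded segments in order. For segment $r$, choose $k$ uniformly from segment $r-1$. Compute an estimate $\hat m$ within distance $1$ of $m_k^0$, using only $o_1,\dots,o_k$ and the recovered values $Z_1,\dots,Z_k$. On each batch of segment $r$, with matrix $A$ of basis rows, subtract $A\hat m$ and apply Lemma 1(b) to recover $A(Z-\hat m)$.
4. Output the recovered $Z$ minus $\sigma G$.

The law of the output depends only on the coset $X+\Lambda$.

### 6.3 Proof of Theorem 2

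By (F1), step 2 fails with negligible probability. For step 3 it suffices to bound the probability of a first error, so we analyze each segment with the true values $Z_1,\dots,Z_k$ supplied.

For segment $r$, let $w=Q_k(Z-\hat m)$. Its length is $k$-admissible whenever
$$|\rho_k-\sqrt{a_k}|\le n^{1/4},\qquad|Q_k(m_k-m_k^0)|^2\le\theta n,\qquad|\hat m-m_k^0|\le1 .$$
By Lemmas 2 and 7 and Markov's inequality, the probability that admissibility fails for some segment is at most
$$O(n^{-2})+\frac{\tilde O(\tau n^2)}{N\cdot\theta n}=\tilde O(\theta).$$

Now condition on $k$, $Z$, $o_1,\dots,o_k$ and $\hat m$, which together determine $w$. For each batch of segment $r$, the rows of $A$ form a uniformly random orthonormal frame in the range of $Q_k$. The noise seen by the polar decoder is $Aw$. If $|w|$ is admissible, Lemmas 3 and 1(b) bound the probability of error on this batch by $1.1n^{-4}+e^{-b}$.

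Summing over batches, the error probability averaged over the construction is $\tilde O(\theta)$. By Markov's inequality it is at most $\theta^{1/2}$, except for a set of constructions of probability at most $\theta^{1/3}$.

The lower bound on $\det\Lambda$ now follows from (2). For the upper bound, let $K_*$ be the closure of $\{f\ge e^{-h(\mu)-n^{2/3}}\}$. This convex body has volume at most $e^{h(\mu)+n^{2/3}}$, and $\mu(K_*)\ge1-n^{-1/3}$ by (F6). Theorem 1 and (1) give $\log\det\Lambda\le h(\mu)+n^{2/3}+\varepsilon n$. ∎

### 6.4 Proof of Corollary 2

The shared randomness includes the nested construction and a vector $\Delta$ uniform on $[0,L)^{\rm coded}$. The encoder runs a sweep for $\mu_2$ on the coded part of $S+\Delta$, and rounds the plain coordinates as in Section 5.4. This yields $v\in\Lambda_2$ with
$$S+\Delta-v=\hat Z+R .$$
By Lemma 5, up to total variation $O(n^{-2})$, the variables $O,V,\hat Z$ are independent and $\hat Z$ has the law of $U+\sigma G$.

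The encoder sends the coset $v+\Lambda_1$. It also sends the plain vector $R$, quantized with step $n^{-3}$ and a shared subtractive dither. The decoder thereby learns $R+\eta$, where $\eta$ is independent uniform noise. This second message costs $O(\delta n\log n)\le\varepsilon n$ nats.

With $v_0$ a representative of the coset, the decoder forms
$$T+\Delta-v_0-(R+\eta)=(v-v_0)+(\hat Z-V-\eta).$$
Because of the Gaussian component $\sigma G$, dropping $\eta$ changes the law of the noise by $O(n^{-2})$. Jointly with $O$, the noise is therefore within $O(n^{-2})$ of $X_1+\sigma G$, where $X_1\sim\mu_1$. The decoder of Section 6.2 for $\Lambda_1$, without its first and last steps, recovers this noise and hence $v$, except with probability $\tilde O(\theta)$.

Put $\hat S=v-\Delta$. Then $S-\hat S=\hat Z+R$, which by Lemma 6 lies in $(1+\varepsilon)K$ except with probability $\tilde O(\sigma^{1/2})$. ∎

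## 7 Discussion

We have shown that one lattice, with polynomial-time algorithms, meets the covering bound and the channel coding bound for any convex body or log-concave noise, up to a polynomially small gap.

The result has limits. The exponent $c$ is small, the running time is a large polynomial, and the construction is randomized and carries no certificate. The decoder corrects random noise, and we give no guarantee against adversarial noise. Unlike the codes of [WM], the lattices are not sparse. It would be interesting to replace the Haar rotation by a sparse or fast transform, and to determine the best exponent attainable in polynomial time.

## Appendix A. Proof of Lemma 1

Let $F$ be Arıkan's $b\times b$ polarizing matrix, viewed as an integer matrix. It has determinant $\pm1$. For $0\le\ell<\log_2q$, consider the binary symmetric-output channel
$$x\mapsto x+e/(2^\ell\gamma)\bmod2,\qquad e\sim N(0,s^2).$$
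Let $B_{\ell,i}(s)$ be the Bhattacharyya parameter of its $i$th synthetic channel. By degradation, $B_{\ell,i}(s)$ is nonincreasing in $\ell$ and nondecreasing in $s$.

Put $\nu=n^{-10}$, and estimate these parameters within $\nu/2$ by simulation. Taking running maxima makes the estimates $\tilde B$ monotone in the same way, with no loss of accuracy. Let $\mathcal I^-=\{\tilde B\le\nu\}$ and $\mathcal I^+=\{\tilde B<1-\nu\}$. Define $\Lambda^\pm(s)$ as the set of vectors $\gamma Fu$, $u\in\mathbb Z^b$, such that the $\ell$th binary digit of $u_i\bmod q$ vanishes whenever $(\ell,i)\notin\mathcal I^\pm$. By monotonicity in $\ell$ these are divisibility conditions, so $\Lambda^\pm(s)$ are lattices. Monotonicity in $s$ gives (d).

**Part (a).** The extra vectors are $2^\ell\gamma$ times the $i$th column of $F$, for $(\ell,i)\in\mathcal I^+\setminus\mathcal I^-$. Fix $\ell$ and follow a random path through the $j=\log_2b$ polarization steps.

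The conditional entropy $H$ satisfies $B^2\le H\le B$, and $\mathbb E\sqrt{H(1-H)}$ contracts by an absolute factor at each step [GX]. So after $\lfloor j/2\rfloor$ steps, one of $B$ and $1-B^2$ is at most $2^{-c_1j}$, except with probability $Cb^{-c}$. Here $c_1\in(0,1)$ is absolute. The relations
$$B^+=B^2,\qquad B\sqrt{2-B^2}\le B^-\le2B$$
from [Ari, KU] show that each further step replaces this small quantity by at most its square or at most its double, with equal probability.

Among the next $\lfloor c_1j/2\rfloor$ steps, at least $c_1j/8$ are squarings, except with probability $Cb^{-c}$. The negative binary logarithm of the quantity is then at least $(c_1j/2)\,2^{c_1j/8}$, and the remaining steps lower it by at most $j$. The final value is negligible, so such an index lies outside $\mathcal I^+\setminus\mathcal I^-$. Summing over $\ell$ proves (a).

**Part (b).** Add a uniform point of $\Lambda^-/L\mathbb Z^b$, so that only the coset matters. Then decode level by level. After subtracting the lower digits, dividing by $2^\ell\gamma$ and reducing modulo $2$, one sees a polar code on the $\ell$th channel. Successive cancellation errs with probability at most $\sum_{\mathcal I^-}B_{\ell,i}\le2\nu b\log_2q$ [Ari]. This recovers $e$ modulo $L$, and $e\in(-L/2,L/2)^b$ except with negligible probability.

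**Part (c).** We follow the randomized rounding argument of [KU]. Let $u$ be uniform on $(\mathbb Z/q)^b$, let $e\sim\varphi_s$, and put $t=\gamma Fu+e\bmod L$. Then $t$ is negligibly far from uniform. Given $t$, the successive cancellation recursion lets us sample the digits of $u$ in order from their conditional laws. Replacing the digits outside $\mathcal I^+$ by fair coins changes the joint law by at most
$$\sum_{(\ell,i)\notin\mathcal I^+}\sqrt{1-B_{\ell,i}^2}\le b\sqrt{3\nu}\,\log_2q=o(n^{-4}).$$

Let $u^0$ be the vector formed by these coin digits. The event that an initial string of digits agrees with those of $u$ is a coset, through $u$, of a fixed subgroup of $(\mathbb Z/q)^b$. So the probability of producing $u$, given $t$ and $u^0$, is a function of $t-\gamma Fu$ alone. The residual $t-\gamma Fu$ therefore has the same law as when the input is $t-\gamma Fu^0$ and all coins are zero. For uniform $t$ we may thus set the coins to zero, which puts $\gamma Fu$ in $\Lambda^+$. Output the residual, reduced to $[-L/2,L/2)^b$. ∎

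## Appendix B. Proof of Lemma 2

Regard $\rho_k$ as a function of $(X,G,G',O)$. If the potential in (3) changes by $dU$, then $m_k$ changes by $-\operatorname{Cov}_{\pi_k}(x,dU)$. By (F2), this vector has length at most $\tau^{-1}(\mathbb E_{\pi_k}|\nabla dU|^2)^{1/2}$. Writing $\Psi^2=\int|x-Z|^2\,\pi_k(dx)$, we obtain
$$|dm_k|\le|dY|+\frac{|dZ|+\Psi\,\|dP_k\|_{\rm op}}{\tau\sigma^2}.$$
Also $|Z-m_k|\le\Psi$. So the gradient of $\rho_k$ is at most $C/(\tau\sigma^2)$ in $(X,G,G')$, and at most $C\Psi/(\tau\sigma^2)$ in $O$.

Since $\Psi\le|Z|+\mathbb E[|X|^2\mid O,Y,P_kZ]^{1/2}$, we have $\|\Psi\|_{20}=\tilde O(\sqrt n)$. The factor $\sqrt n$ is canceled by the Poincaré constant of $SO(n)$. By (F1),
$$\|\rho_k-\mathbb E\rho_k\|_{20}=\tilde O\big(1/(\tau\sigma^2)\big).$$
As $|\sqrt{a_k}-\mathbb E\rho_k|\le\|\rho_k-\mathbb E\rho_k\|_2$, it follows that $\|\rho_k-\sqrt{a_k}\|_{20}\le n^{1/10}$. Markov's inequality gives the bound $(n^{1/10-1/4})^{20}=n^{-3}$. ∎

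## Appendix C. Proof of Lemma 3

Put $m=n-k\ge\delta n$, $m'=m-b-2$ and $\rho=|w|$. The density of $Aw$ is
$$\frac{\Gamma(m/2)}{(\pi\rho^2)^{b/2}\,\Gamma((m-b)/2)}\Big(1-\frac{|y|^2}{\rho^2}\Big)_+^{m'/2}\le\Big(\frac m{m'}\Big)^{b/2}\varphi_{s'}(y),\qquad s'^2=\frac{\rho^2}{m'}.$$
The prefactor is $1+o(1)$ because $b^2=o(m)$. By (4) and admissibility,
$$|s'^2-s_r^2|=\tilde O(\sqrt\theta/\delta)\le b^{-3}.$$
For $|y|\le b$ this gives $\log(\varphi_{s'}/\varphi_{s_r})\le Cb^{-3}(b\sigma^{-2}+b^2\sigma^{-4})=o(1)$. Since $s'\le2\log n$, the mass outside the ball is at most $\exp(-cb^2/\log^2n)\le e^{-b}$. ∎

## Appendix D. Proof of Lemma 4

We use concentration of the log-density over rotations, as in [EK]. Condition on $o_1,\dots,o_k$, $Y$ and $P_kZ$, and let $W=X-m_k$. Its law $\pi$ is centered and $\tau$-strongly log-concave. The matrix $A$ is a fixed frame multiplied by an independent Haar rotation of the range of $Q_k$. We have
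$$p_A(y):=p(Am_k+y)=\mathbb E_\pi\,\varphi_\sigma(y-AW).$$

Fix $y$ with $|y|\le b$. Let $H=|y-AW|^2/(2\sigma^2)$, and let $\pi'\propto e^{-H}\pi$ have mean $\bar w$. Since $H\ge0$, Jensen's inequality gives
$$D(\pi'\|\pi)\le\mathbb E_\pi H\le(b^2+b/\tau)/(2\sigma^2).$$
By (F2), $|\bar w|\le\sigma^{-C}$ and $\operatorname{Cov}\pi'\preceq I/\tau$. Therefore
$$\nabla_A\log p_A(y)=\sigma^{-2}\big((y-A\bar w)\bar w^{\mathsf T}-A\operatorname{Cov}\pi'\big)$$
has Hilbert–Schmidt norm at most $\sigma^{-C}\le n^{1/20}$.

Let $\bar p=\mathbb E_Ap_A$. Since $\mathbb E_A\log p_A(y)\le\log\bar p(y)$, (F3) yields
$$\mathbb P_A\big(p_A(y)>2\bar p(y)\big)\le e^{-\sqrt n}.$$
As $p_A\le\sigma^{-b}$ and the ball has volume at most $(2b)^b$, the expectation of $\int_{|y|\le b}p_A\mathbf 1\{p_A>2\bar p\}$ is negligible.

Now $\bar p$ is the density of $AQ_k(Z-m_k)$. Write $\bar p=p_1+p_2$, according to whether or not $\rho_k$ is admissible. By Lemma 3, $p_1\le1.1\varphi_{s_r}$ on the ball, and $p_1$ has mass at most $e^{-b}$ outside it. By Lemma 2, the expected mass of $p_2$ is at most $n^{-3}$. The lemma follows on taking expectations in
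$$\xi\le\int_{|y|\le b}p_A\mathbf 1\{p_A>2\bar p\}+2\int p_2+\int_{|y|>b}p_A .\qquad∎$$

## Appendix E. Proof of Lemma 7

Let $(W_s)$ be an independent standard Brownian motion and put $Y_s=sX+W_s$, so that we may take $Y=Y_\tau/\tau$. Let $\Gamma_{k,s}$ be the conditional covariance of $X$ given $(O,P_kZ,Y_s)$. As a function of $s$, the conditional mean is a martingale with differential $\Gamma_{k,s}\,d\tilde W_s$, where $\tilde W$ is a Brownian motion [Eld, EM]. It runs from $m_k^0$ to $m_k$, so
$$\mathbb E|Q_k(m_k-m_k^0)|^2=\int_0^\tau\mathbb E\operatorname{Tr}(\Gamma_{k,s}Q_k\Gamma_{k,s})\,ds.\tag{7}$$

Fix $s$ and write $\Gamma=\Gamma_{k,s}$. Given $o_1,\dots,o_k$, $P_kZ$ and $Y_s$, the vector $o=o_{k+1}$ is uniform on the unit sphere in the range of $Q_k$. The best linear use of $Z_{k+1}$ lowers the mean squared error in $X$ by $|\Gamma o|^2/(o^{\mathsf T}\Gamma o+\sigma^2)$.

On the sphere, $\mathbb E_o|\Gamma o|^4\le3(\mathbb E_o|\Gamma o|^2)^2$. Hölder's inequality then gives $(\mathbb E_o|\Gamma o|)^2\ge\frac13\mathbb E_o|\Gamma o|^2$. By Cauchy–Schwarz,
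$$\mathbb E_o\frac{|\Gamma o|^2}{o^{\mathsf T}\Gamma o+\sigma^2}\ge\frac{(\mathbb E_o|\Gamma o|)^2}{\mathbb E_o[o^{\mathsf T}\Gamma o]+\sigma^2}\ge\frac{\operatorname{Tr}(\Gamma Q_k\Gamma)}{3(\operatorname{Tr}\Gamma+n)}.$$
The total decrease over all $k$ is at most $\operatorname{Tr}\operatorname{Cov}X\le n\log n$. Hence
$$\sum_{k<n}\mathbb E\,\frac{\operatorname{Tr}(\Gamma_{k,s}Q_k\Gamma_{k,s})}{\operatorname{Tr}\Gamma_{k,s}+n}\le3n\log n .$$

By (F1) and Jensen's inequality, $\|\operatorname{Tr}\Gamma\|_p\le Cp^2n\log n$. Taking $p=\log n$ shows that the event $\operatorname{Tr}\Gamma>n\log^6n$ contributes negligibly to $\mathbb E(\operatorname{Tr}\Gamma)^2$. Since $\operatorname{Tr}(\Gamma Q_k\Gamma)\le(\operatorname{Tr}\Gamma)^2$, we conclude that
$$\sum_{k<n}\mathbb E\operatorname{Tr}(\Gamma_{k,s}Q_k\Gamma_{k,s})=\tilde O(n^2)$$
uniformly in $s$. Substituting into (7) completes the proof. ∎
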